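# Positivity of Chern characters and the characterization of projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let X be a Fano manifold, not a projective space, whose first m Chern characters are positive. We prove that every free rational curve on X has anticanonical degree at least 2^m − 1, so that dim X ≥ 2^m − 1. This settles the logarithmic characterization of projective space conjectured by Araujo, Beheshti, Castravet, Jabbusch, Makarova, Mazzon, Taylor and Viswanathan. We also show that such manifolds are covered by rational m‑folds, and that projective spaces are the only toric 2‑Fano manifolds.

## 1. Introduction

We work over ℂ. A class of codimension k is *positive* (resp. *nef*) if it has positive (resp. non‑negative) degree on every k‑dimensional subvariety. For m ≤ n, a Fano n‑fold X is *m‑Fano* if ch_k(X) is positive for 1 ≤ k ≤ m.

Araujo and Castravet [AC] asked whether ℙⁿ is the only n‑Fano n‑fold. It was conjectured in [A+1] that logarithmically many Chern characters suffice. In the form stated by Suzuki [Su2, Conjecture 1.1], the conjecture says that a ⌈log₂(n+2)⌉‑Fano n‑fold is ℙⁿ. This is optimal, since the quadric has k!·ch_k(Qⁿ) = (n+2−2^k)h^k. (The arXiv version of [A+1] has n+1 in place of n+2. The two bounds differ only for n = 2^m−1, where the quadric shows that n+2 is needed.)

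The following was known.

- The conjecture holds for rational homogeneous spaces of Picard number one and for Fano manifolds of index at least n−2 [A+1]. Weighted complete intersections are treated in [Vi]. To my knowledge, even the question of Araujo and Castravet was open in general.
- Higher Fano manifolds are covered by rational m‑folds under additional hypotheses. This is due to de Jong and Starr [dJS2] for m = 2 and to [AC] for m = 3. For general m, Suzuki [Su1] and Nagaoka [Na] require a minimal family of rational curves of dimension at least m²−m−1, and Suzuki [Su2] requires lower bounds such as ch_k ≥ (m+1)/k!.
- The conjecture that toric 2‑Fano manifolds are projective spaces holds in dimension at most 8 [SSS] and in further special cases; see [A+2].

**Theorem A.** *Let X be an m‑Fano manifold of dimension n, not isomorphic to ℙⁿ. Then −K_X·C ≥ 2^m−1 for every free rational curve C, and n ≥ 2^m−1. In particular, a ⌈log₂(n+2)⌉‑Fano n‑fold is isomorphic to ℙⁿ.*

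**Corollary A′.** *Every m‑Fano manifold is covered by rational varieties of dimension m.*

The proof rests on two further theorems. Call an immersion ℙ^r → X with r ≥ 1 and trivial normal bundle a *leaf*.

**Theorem B.** *Let X be a projective manifold with nef ch₂ that admits a leaf ℙ^r → X. Then a finite étale cover of X is a ℙ^r‑bundle over a compact manifold. If moreover X is rationally connected and ch₂(X) is positive, then X ≅ ℙ^r.*

Every smooth projective toric n‑fold contains an open set ℙ^r×(ℂ\*)^{n−r} with r ≥ 1 [Ba, Proposition 3.2]. So Theorem B proves the toric conjecture, even without the Fano hypothesis.

**Corollary B′.** *A smooth projective toric variety of dimension at least 2 with positive ch₂ is a projective space.*

**Theorem C.** *Let Y ⊂ ℙ^{d+c} be a nondegenerate manifold of dimension d with −K_Y = (d+1−p)h, where h is the hyperplane class and p ≥ 1.*

1. *If d ≥ 4p−1, then c ≤ p.*
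2. *If d ≥ 6p, then the normal bundle has total Chern class ∏_{j=1}^{c}(1+y_j h) for some positive integers y_j.*

Part (2) is a numerical form of Hartshorne's conjecture for Fano manifolds of large index; see [IR] for that problem. We do not claim that Y is a complete intersection.

To prove Theorem A we use Suzuki's chain H₁, H₂, … of iterated minimal families. Theorem B and §4 exclude the case where H₁ is a projective space. For m ≥ 5, positivity then forces H₂ to be a quadric or to satisfy the hypothesis of Theorem C(2). The integrality of the y_j produces the number 2^m.

## 2. Preliminaries

Write s_k = k!·ch_k. This is an integral class, and s₀ is the rank.

A *pointed ℙ¹‑bundle* is a ℙ¹‑bundle π: U → R with a section σ. Let ψ be the conormal bundle of σ. For a vector bundle E on U,

$$\pi_*s_k(E)=\sum_w \frac{w^k-(w-\psi)^k}{\psi},\tag{1}$$

where w runs over the virtual Chern roots of Rπ_\*E(−σ). Indeed, K(U) is generated over K(R) by 𝒪 and 𝒪(σ), and the formula is immediate for their twists.

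Let X be a Fano n‑fold and x ∈ X a general point. A *minimal family* H is a component of the normalized space of rational curves through x of least anticanonical degree. We use the following facts; see [Ko] and [AC, §2].

- H is smooth and projective. If d = dim H, its curves have anticanonical degree d+2, and T_X restricts to a general one as 𝒪(2)⊕𝒪(1)^d⊕𝒪^{n−d−1}.
- We have d+2 ≤ n unless X ≅ ℙⁿ [CMSB].
- All curves of H are immersed at x, and only finitely many are singular at x. The tangent map τ: H → ℙ(T_xX) is finite [Ke] and birational onto its image [HM]. Put L = τ\*𝒪(1).
- The universal family π: U → H is a pointed ℙ¹‑bundle with ψ = L. If e: U → X is the evaluation map, then T = π_\*e\* preserves positivity and integrality.

Since Rπ_\*e\*T_X(−σ) = T_H+𝒪+L in K‑theory, (1) gives the formula of [AC]. Writing s_j = s_j(H) on the right‑hand sides,

$$\begin{aligned}T(s_2(X))&=2s_1-dL,\\ T(s_3(X))&=3s_2-3s_1L+(d+2)L^2,\\ T(s_4(X))&=4s_3-6s_2L+4s_1L^2-dL^3.\end{aligned}\tag{2}$$

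We also quote three results.

**(F1)** If X is 3‑Fano and d ≥ 2, then H is 2‑Fano [AC, Theorem 1.4(3)].

**(F2)** A Fano d‑fold of pseudoindex greater than d/2+1 has Picard number one [Wi].

**(F3)** Let Y ⊂ ℙ^N be a Fano d‑fold with Pic Y = ℤh and index ι > d/2+1. Then the lines through a general point form a smooth irreducible nondegenerate subvariety of ℙ^{d−1} of dimension ι−2 ([Hw, §2]; see also [IR]).

## 3. Proof of Theorem B

**Lemma 3.1.** *Let S → B be a morphism from a smooth projective surface to a smooth curve, with general fibre Φ ≅ ℙ¹. Let σ₁ ≠ σ₂ be sections and put Θ = σ₁+σ₂−(σ₁·σ₂)Φ. Let G and N be torsion‑free sheaves such that G|_Φ is a sum of copies of 𝒪(1) and N|_Φ is trivial. Then*

$$s_2(G)\le c_1(G)\cdot\Theta,\qquad s_2(N)\le 0 .$$

*In each case equality implies that the sheaf is locally free. In the second case it also implies that N is trivial on each fibre component meeting σ₁.*

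*Proof.* Passing to the double dual strictly increases s₂ unless the sheaf is locally free. So we may assume that G and N are bundles. One has χ(−σ₁) = 0 and χ(−Θ) = −χ(𝒪_S). Riemann–Roch therefore gives

$$s_2(G)-c_1(G)\cdot\Theta=\chi(G(-\Theta))+\chi(G^\vee),\qquad s_2(N)=\chi(N(-\sigma_1))+\chi(N^\vee(-\sigma_1)).$$

Each of these four bundles restricts to Φ as a sum of copies of 𝒪(−1). Its Euler characteristic is thus minus the length of its first higher direct image on B. This proves the inequalities.

If s₂(N) = 0, the last two higher direct images vanish. Then H¹(C,N(−1)) = H¹(C,N^∨(−1)) = 0 for each fibre component C meeting σ₁, so N|_C is trivial. ∎

The main point is that leaves cannot degenerate.

**Proposition 3.2.** *Assume that ch₂(X) is nef. Let B° be a dense open subset of a smooth projective curve B, and let f: ℙ^r×B° → X be a family of leaves. After a finite base change, f extends to a family of leaves P → X, where P → B is a ℙ^r‑bundle.*

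*Proof.* Let Y be the normalization of X×B in the function field of ℙ^r×B°. It equals ℙ^r×B° over B°, and we keep the name f for the map Y → X. After a base change, Y → B has reduced fibres. For each b ∈ B∖B°, choose two components D_b and D′_b of Y_b, possibly equal.

**Step 1: a model.** Let t be a local parameter at b. Choose affine coordinates g₁,…,g_r on the generic fibre that are regular at the generic point of D_b. If 1,g₁,…,g_r are linearly dependent on D_b, make an affine change of coordinates so that g₁ vanishes on D_b, and replace g₁ by g₁/t. This lowers the order of the relative form dg₁∧…∧dg_r along D_b. That order is non‑negative, so the process stops.

We obtain a ℙ^r‑bundle P → B and a birational map ρ: Y ⇢ P, which is an isomorphism over B°. The closure W_b of ρ(D_b) spans P_b; in particular, it is not a point. Let a_b, a′_b ≥ 0 be the orders of the Jacobian of ρ along D_b and D′_b.

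**Step 2: a lower bound from nefness.** Let 𝔾 → B be the relative Grassmannian of lines in P. Choose a smooth projective modification 𝒢 → 𝔾, which is an isomorphism over B°, on which the family of lines extends to a flat family π: 𝒰 → 𝒢 of curves in Y. The divisor λ = π_\*s₂(f\*T_X) is nef. On a general fibre of g: 𝒢 → B it is r+1 times the Plücker class, which is the anticanonical class. Hence M = g_\*(K_{𝒢/B}+λ) is a line bundle.

Suppose that deg M < 0. Then λ−g\*M is nef and big, so H¹(𝒢, K_𝒢+λ−g\*M) = 0 by Kawamata–Viehweg vanishing. But this group contains H¹(B,K_B) ≠ 0. Hence deg M ≥ 0. Since K_{𝒢/B}+λ−g\*M is effective and vertical,

$$\lambda\cdot\Gamma\ \ge\ -K_{\mathcal G/B}\cdot\Gamma\quad\text{for every curve }\Gamma\text{ dominating }B.\tag{3}$$

**Step 3: a test surface.** Let O_b ⊂ D_b×D′_b be the dense open set of pairs (p,q) such that:

- Y → B is smooth at p and q, and f|Y_b is an immersion at both points;
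- ρ is regular at p and q, and ρ(p) ≠ ρ(q);
- the map Y×_B Y ⇢ 𝒢 that sends two points to their line is regular at (p,q).

Near O_b, the exceptional divisor K_{𝒢/𝔾} pulls back to κ_b(D_b×D′_b) for some integer κ_b. We claim that

$$\kappa_b\le a_b+a'_b.\tag{4}$$

Let V be the complement of the diagonal in P×_B P. It is smooth over 𝔾. Near O_b, the map ρ×ρ factors through birational morphisms of smooth varieties Y×_B Y → V×_𝔾 𝒢 → V. Comparing Jacobians gives (4).

Fix any pairs (p_b,q_b) ∈ O_b. By weak approximation for ℙ^r over ℂ(B), there are two sections of Y, one through all the p_b and one through all the q_b. The lines joining them form a ruled surface in P. After a base change B′ → B, of degree ν say, this ruled surface S₀ has a smooth modification S with reduced fibres and a morphism S → Y. We take S = S₀ over B°.

Each fibre of S above b is connected, and its image in Y contains the distinct points p_b and q_b. So it has components C₁ and C₂, not contracted in Y, whose images contain p_b and q_b respectively. Choose new sections σ₁ and σ₂ of S → B′ through general points of all the C₁ and all the C₂ respectively. Then (σ₁,σ₂) still passes through O_b above b. Moreover, f is an immersion on the fibres of S at every point of σ₁ and σ₂.

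Let Γ: B′ → 𝒢 be the curve defined by this family of lines, and let E be the pullback of T_X to S. Then s₂(E) = λ·Γ.

**Step 4: the opposite inequality.** Let A ⊂ F ⊂ E be the saturated subsheaves that extend T_{S/B′} and the pullback of T_{Y/B} from the part over B°. Define Θ as in Lemma 3.1.

Near σ_i we have A = T_{S/B′}, so A·σ_i = σ_i² = Θ·σ_i. Thus A−Θ has degree zero on Φ, σ₁ and σ₂. The Hodge index theorem gives

$$A^2-A\cdot\Theta=(A-\Theta)^2\le0,$$

with equality only if A ≡ Θ. Applying Lemma 3.1 to F/A and E/F and adding, we get

$$s_2(E)\le c_1(F)\cdot\Theta.\tag{5}$$

Near σ_i, the sheaf F is the pullback of T_{Y/B}. The images σ̄_i ⊂ S₀ are disjoint above B∖B°. Hence σ̄₁·σ̄₂ = σ₁·σ₂, and σ̄₁+σ̄₂−(σ₁·σ₂)Φ ≡ −K_{S₀/B′}. Therefore

$$c_1(F)\cdot\Theta=K_{P/B}\cdot K_{S_0/B'}-\nu\sum_b(a_b+a'_b).$$

Write S₀ ⊂ P×_B B′ as ℙ(𝒲) ⊂ ℙ(𝒱) for a rank two subbundle 𝒲 ⊂ 𝒱. Then

$$K_{P/B}\cdot K_{S_0/B'}=2\deg\mathcal V-(r+1)\deg\mathcal W=-K_{\mathbb G/B}\cdot\Gamma .$$

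By (4) and (3), we obtain c₁(F)·Θ ≤ −K_{𝒢/B}·Γ ≤ s₂(E). So equality holds in (5). Consequently A and F are subbundles of E, A ≡ Θ, and E/F is trivial on C₁.

**Step 5: Y = P.** Let C be a component of a fibre of S above b that f does not contract. The differential gives a nonzero map T_C → A|_C, so 2 ≤ A·C = (σ₁+σ₂)·C. Hence C = C₁ = C₂.

The image of C in Y_b is an irreducible curve through p_b and q_b. Each of these points lies on only one component of Y_b, so D_b = D′_b. The components were arbitrary, so Y_b is irreducible.

The image of C in P_b is the line through ρ(p_b) and ρ(q_b), and it lies in W_b. The pair in O_b was arbitrary, so W_b is linear, and hence W_b = P_b. Thus ρ is an isomorphism in codimension one. It takes a relatively ample divisor on Y to a relatively ample divisor on P, so it is an isomorphism.

**Step 6: f|P_b is a leaf.** Now C is a line in P_b. The map T_{P_b}|_C → F|_C is an injection of bundles of the same rank and the same degree r+1, so it is an isomorphism.

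The sheaf 𝒩 = coker(T_{P/B} → f\*T_X) is flat over B. Its restriction 𝒩_b has projective dimension at most one. It is locally free near the line C, hence in codimension one, so it is torsion‑free. It is trivial on C and on nearby lines.

A section of 𝒩_b that vanishes at a point of C therefore vanishes on the nearby lines through that point, and so is zero. By semicontinuity, h⁰(𝒩_b) ≥ n−r. We obtain an injection 𝒪^{n−r} → 𝒩_b. It is an isomorphism because the Hilbert polynomials agree. Hence f|P_b is a leaf. ∎

*Proof of Theorem B.* Leaves form an open subset of Hom(ℙ^r,X), which is smooth because H¹(f\*T_X) = 0. The group PGL_{r+1} acts properly on it, since a family of leaves over a smooth curve B is the normalization of X×B in its function field. The action is also free: an automorphism preserving f has a fixed point, and f is injective near that point.

The quotient Z of a connected component is therefore a smooth separated algebraic space of finite type and dimension n−r. It carries a ℙ^r‑bundle X̃ → Z with an étale map X̃ → X. By Proposition 3.2, Z is proper. So X̃ → X is finite étale.

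If X is rationally connected, it is simply connected, and X̃ = X. Suppose that dim Z > 0. We argue as in [dJS1]. Pull the bundle back along a nonconstant map ℙ¹ → Z, and write it as ℙ(𝒱) with 𝒱 split. Let 𝒲 ⊂ 𝒱 be the sum of two summands of largest degree. Then ℙ(𝒲) maps onto a surface in X, and

$$s_2(X)\cdot\mathbb P(\mathcal W)=2\deg\mathcal V-(r+1)\deg\mathcal W\le0 .$$

So ch₂(X) is not positive. ∎

**Corollary 3.3.** *If X is 2‑Fano and has a minimal family (H,L) ≅ (ℙ^d,𝒪(1)) with d ≥ 0, then X is a projective space.*

*Proof.* The universal family is the blow‑up of ℙ^{d+1} at a point o, and the evaluation map factors through a morphism g: ℙ^{d+1} → X [AC, Lemma 2.3]. This is an immersion at o, because all curves of H are immersed at x.

On each line through o, the cokernel of dg is globally generated of degree zero, so it is a trivial bundle. Thus g is an immersion whose normal bundle is trivial on all lines through o. Such a bundle is trivial [OSS, I.3.2.1]. Now apply Theorem B. ∎

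## 4. Veronese families

**Proposition 4.1.** *Let X be 2‑Fano with a minimal family (H,L) ≅ (ℙ^d,𝒪(a)), where d ≥ 1 and either a = 2 or (d,a) = (1,3). Then ch₃(X) is not nef.*

*If a = 2, there is a morphism f: Q³ → X that takes lines to curves in the numerical class of the curves of H. Moreover, f\*s₂(X) has degree 2 on a hyperplane section, and deg f\*s₃(X) ≤ −(d+5).*

*Proof.* By (2), s₂(X) has degree 2(d+1)−ad on the ruled surface over a line of H. This degree is 2 if a = 2, and 1 if a = 3.

Let ℓ ≅ ℙ¹ → X be a general curve of the family. Consider pairs consisting of a point x ∈ ℓ and a pointed free curve of the family whose marked point maps to the image of x. They form a smooth scheme over ℓ. The pointed curves (ℓ,x) give a section Δ, with normal bundle 𝒪(−1)^d. Let ℋ → ℓ be the component containing Δ. Its general fibre is ℙ^d.

We shall construct:

- a ruled surface R ≅ 𝔽₁ over ℓ;
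- a map R° → ℋ over ℓ, where R∖R° is finite, that embeds a neighbourhood of the negative section, takes that section to Δ, and maps general fibres isomorphically to lines;
- an extension of the family over R° to a pointed ℙ¹‑bundle U → R with a morphism f: U → X.

We also write Δ for the negative section of R.

**Step 1: the case a = 3.** Compactify the surface ℋ and contract the fibre components that do not meet Δ. This gives R and R°. Let U° → R° be the family, and let U be the normalization of R×X in the function field of U°.

Suppose that U → R has a two‑dimensional fibre. Then some fibre of U → ℓ has two components that map onto surfaces in X. This is impossible, because s₂(X) is positive and integral and has degree 1 on that fibre.

So U is isomorphic in codimension one to any ℙ¹‑bundle over R that extends U°. Such a bundle exists because R is a smooth surface. The two are isomorphic, as in Step 5 of §3. The closure of the marked section is finite and birational over R, so it is a section.

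**Step 2: the surface R when a = 2.** The tangent map τ: ℋ ⇢ ℙ(T_X|_ℓ) is an immersion along Δ. The second fundamental forms of the τ(ℋ_x) at Δ(x) define a homomorphism

$$\mathrm{II}:\ S^2(\mathcal O(-1)^d)\to \mathcal Hom(\mathcal O(2),\mathcal O^{n-d-1}).$$

Both sides are sums of copies of 𝒪(−2), so II is constant; this observation is due to Mok [Mo]. It is nonzero, since the general τ(ℋ_x) has degree 2^d > 1. Choose a subbundle v: 𝒪(−1) ⊂ 𝒪(−1)^d such that II(v,v) vanishes nowhere.

For general x, let Γ_x ⊂ ℋ_x be the line through Δ(x) with direction v. Let R be the normalization of the closure of the union of the conics τ(Γ_x) in ℙ(T_X|_ℓ). Let R° be the normalization of the closure of ⋃Γ_x in the open part of ℋ where the curves are immersed at the marked point and τ is quasi‑finite. By Zariski's main theorem, R° is an open subset of R. It contains Δ and the general fibres.

Each fibre R_x has degree two. Suppose that R_x is smooth at Δ(x) and τ|R_x is unramified there. Then its tangent direction is v, so the component through Δ(x) cannot map to a line. Hence one of the following holds:

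1. R_x is a smooth conic.
2. R_x ≅ ℙ¹ is a double cover of a line, ramified at Δ(x).
3. Every component of R_x passes through Δ(x) and maps isomorphically to a line.

In particular, R∖R° is finite.

Let β ∈ R. Choose a local function y on X whose differential is nonzero in the direction τ(β). On each curve parametrized by R° near β, there is a unique projective coordinate w that vanishes at the marked point and satisfies y = y(0)+w+O(w³). These coordinates trivialize the family near β. So it extends to a pointed ℙ¹‑bundle U → R with ψ = τ\*𝒪(1).

The map f: U ⇢ X is regular along the marked section σ. Indeed, pull back a function that is regular near the relevant point of X. If its polar divisor contained σ(β), it would meet the Cartier divisor σ in an isolated point, which is impossible.

We now exclude cases 2 and 3. In case 2, the map R_x ⇢ ℋ is invariant under the covering involution, because τ embeds a neighbourhood of Δ(x) in ℋ. Using the coordinates w, both U|R_x and f descend to the line. So in both cases we obtain a pointed ℙ¹‑bundle over a line with σ² = −1.

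Contracting σ gives a map ℙ² ⇢ X. It is regular along a line that maps to ℓ, and it is an immersion at a point of that line. The pencil of lines through a general point x′ ∈ ℓ then gives a curve of L‑degree one in ℋ_{x′}. This contradicts L = 𝒪(2).

Thus all fibres of R are smooth conics. The normal bundle of Δ in R is v, so R ≅ 𝔽₁.

**Step 3: regularity of f when a = 2.** The bundle ψ has degree 2 on fibres and degree −2 on Δ, so ψ = 𝒪(2Δ). Pointed ℙ¹‑bundles with this ψ are classified by H¹(𝔽₁,𝒪(2Δ)) = ℂ, up to scalars. Our class is nonzero, because U|_Δ is ℓ×ℓ marked by the diagonal.

The same description applies to the family of lines in Q³ that meet a fixed line ℓ₀. So U is isomorphic to that family. The resulting morphism U → Q³ is an isomorphism away from ℓ₀, and its fibre over x ∈ ℓ₀ is σ(R_x) ∪ (Δ×{x}). The map f is regular along these fibres and contracts them.

Hence f descends to a map f: Q³ ⇢ X that is regular along ℓ₀. It is an immersion there, because each τ(R_x) is a smooth conic. It is also regular along the tangent hyperplane section Σ_x at a general point x ∈ ℓ₀. Since Σ_x is ample, the indeterminacy locus is finite.

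Suppose that p is a point of indeterminacy. The normalized graph of f contains a divisor D over p that is finite over X. The tangent hyperplane section Σ_p is singular at p, so its total transform contains D with multiplicity at least 2. Its strict transform also maps onto a surface, because Σ_p meets ℓ₀. So s₂(X) has degree at least 3 on the total transform of Σ_p. But it has degree 2 on the linearly equivalent divisor Σ_x. This contradiction shows that f is a morphism.

**Step 4: computing s₃.** Let a be 2 or 3, let Φ be a fibre of R, and put E = f\*T_X on U. Then ψ·Φ = a and ψ·Δ = −2, so ψ² = a²−4a.

Let 𝒯 be the vector bundle on R that extends the pullback of T_{ℋ/ℓ}. The sheaf R¹π_\*E(−σ) has finite length. The quotient π_\*E(−σ)/π_\*T_π(−σ) is torsion‑free with double dual 𝒯.

The line bundle T_{R/ℓ} = 𝒪(2Δ+Φ) is a subbundle of 𝒯 along Δ and along general fibres. So the quotient 𝒬 is torsion‑free. It restricts to 𝒪(1)^{d−1} on Φ and has degree 1−d on Δ, so c₁(𝒬) = (d−1)Δ. Lemma 3.1 gives s₂(𝒬(−Δ)) ≤ 0. Altogether,

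$$\mathrm{ch}\,R\pi_*E(-\sigma)=1+e^{\psi}+e^{2\Delta+\Phi}+(d-1)e^{\Delta}-k[\mathrm{pt}],\qquad k\ge0 .$$

By (1),

$$\deg s_3(E)=(d+2)(a^2-4a)+3(d+3-a)-6k.$$

This is at most −(d+5) if a = 2, and at most −6 if (d,a) = (1,3). ∎

## 5. Proof of Theorem C

**Part (1).** By (F2) and (F3), the lines through a general point of Y form a smooth irreducible nondegenerate variety V ⊂ ℙ^{d−1}. It has codimension p and dimension e = d−1−p ≥ 3p−2.

We use two theorems of Zak [Za]. The secant variety of V is ℙ^{d−1}, because e > 2p−4. Also, a hyperplane is tangent to V along a locus of dimension at most p−1.

The quadrics of the second fundamental form of Y contain V. The partial derivatives of the cubics of the third fundamental form belong to the second fundamental form [GH, §1]. These cubics are therefore singular along V. So they contain its secant variety, and they vanish identically. Since Y is nondegenerate, the second fundamental form then consists of c independent quadrics.

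It remains to show that h⁰(I_V(2)) ≤ p; compare [La]. Suppose otherwise. Near a general point z of the affine cone V̂, choose a holomorphic family of nonzero symmetric forms Q_z ∈ H⁰(I_V(2)) with Q_z(z,·) = 0. Differentiating in a direction u ∈ T_zV̂ gives

$$Q_z(u,\cdot)=-(\partial_uQ)(z,\cdot).$$

The right side vanishes on T_zV̂. Thus Q_z has an isotropic subspace of codimension p, and so has rank at most 2p.

Projection from the vertex of Q_z maps V to a quadric of dimension at most 2p−2. Its general fibre has dimension at least e−2p+2 ≥ p. A single tangent hyperplane of Q_z is tangent to V along such a fibre. This contradicts Zak's theorem.

**Part (2).** The twisted normal bundle E = N_Y(−1) is globally generated of rank c, with det E = 𝒪(p). By part (1), 2c ≤ d−c. The Barth–Larsen theorem [Lz, §3.2] gives H^{2j}(Y,ℤ) = ℤh^j for j ≤ c. So c(E) = ∏(1+x_i h), where ∏(1+x_i t) has non‑negative integer coefficients.

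It suffices to show that the algebraic integers x_i are rational. They are then non‑negative integers, and we take y_i = x_i+1.

We use the Le Potier–Sommese vanishing theorem [EL, Proposition 1.7]: if A is an ample line bundle, then H^i(K_Y⊗Λ^jE⊗A) = 0 for i > c−j. Let p < k < d+1−p. The theorem gives H^i(Λ^jE(−k)) = 0 for i > c−j. Applied to the Serre dual bundle K_Y⊗Λ^{c−j}E(k−p), it gives the same vanishing for i < d−j. Since d > c, all cohomology vanishes.

So the polynomial χ_j(k) = χ(Λ^jE(k)) vanishes at k = −p−1,…,−(d−p). The polynomials of degree at most d with these zeros have the basis $\binom{k-i+d}{d}$, −p ≤ i ≤ p. Let q be the shift operator k ↦ k−1. Then

$$\chi_j=P_j(q)\binom{k+d}{d},$$

where P_j is a Laurent polynomial with exponents in [−p,p]. By Kodaira vanishing, χ₀ also vanishes at −1,…,−p. Hence P₀ has exponents in [0,p]. Moreover P₀(1) = deg Y ≠ 0.

By Riemann–Roch, χ_j(k) = Σ_{|I|=j} χ₀(k+Σ_{i∈I}x_i). The annihilator of $\binom{k+d}{d}$ in ℂ[[q−1]] is generated by (q−1)^{d+1}. So P(z,q) = Σ_j(−z)^jP_j(q) satisfies

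$$P(z,q)\equiv P_0(q)\prod_i(1-zq^{-x_i})\pmod{(q-1)^{d+1}}.\tag{6}$$

It follows that

$$P(z,q)\,P(-z,q)\,P_0(q^2)-P(z^2,q^2)\,P_0(q)^2$$

is divisible by (q−1)^{d+1}. Its exponents in q lie in [−2p,4p]. Since d ≥ 6p, it is zero. Thus the rational function F = P/P₀ satisfies the exact identity

$$F(z,q)\,F(-z,q)=F(z^2,q^2).$$

Put q = e^{−u}, and factor F = ∏(1−z·e^{f_i(u)}), where the f_i are Puiseux series vanishing at u = 0. The identity says that the multisets {2f_i(u)} and {f_i(2u)} agree. The j‑th elementary symmetric function of the f_i is a power series in u, so it must be a constant multiple of u^j. Hence f_i = ξ_i u for constants ξ_i.

Each q^{−ξ_i} is algebraic over ℂ(q), so ξ_i ∈ ℚ. By (6), the ξ_i and the x_i have the same power sums up to degree d ≥ c. So they agree up to order. ∎

## 6. Proof of Theorem A

Let X ≇ ℙⁿ be m‑Fano. Let (H₁,L₁) be a minimal family, of dimension d₁, and put t₁ = d₁+2. This is the least anticanonical degree of a free rational curve, and t₁ ≤ n. We must show that

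$$t_1\ge 2^m-1.$$

This is trivial for m = 1. For m ≥ 2, Corollary 3.3 gives d₁ ≥ 1, which settles m = 2. Assume from now on that m ≥ 3.

### 6.1. The second family

By (2), the class −2K_{H₁}−d₁L₁ is positive, so H₁ is Fano. If (H₁,L₁) ≅ (ℙ^{d₁},𝒪(a)), then a ≤ 2 or (d₁,a) = (1,3). Corollary 3.3 and Proposition 4.1 exclude these cases.

So H₁ is not a projective space. In particular d₁ ≥ 2, and H₁ is 2‑Fano by (F1). The curves of a minimal family (H₂,L₂) of H₁ have anticanonical degree at most d₁, and hence L₁‑degree one.

The tangent map of H₁ is a local embedding at a general point, and it maps these curves isomorphically to lines. So they are determined by their tangent directions, and the summands of their normal bundles have degree at most one. Hence H₂ is embedded in ℙ^{d₁−1} by its own tangent map. By Corollary 3.3 applied to H₁, it is neither a point nor a linear space.

### 6.2. The recursion

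Put H₀ = X. Suppose that we have H₁,…,H_i, where each H_j with j ≥ 2 is a minimal family of H_{j−1} consisting of curves of L_{j−1}‑degree one. Put

$$d_j=\dim H_j,\qquad c_j=d_{j-1}-1-d_j,\qquad t_k=T^k(s_k(X))\quad(k\le i).$$

Thus c_j is the codimension of H_j ⊂ ℙ^{d_{j−1}−1}, and c₂ ≥ 1. For k ≤ m, the number t_k is a positive integer.

For j ≥ 1 we have T(L_j) = 1, and T(αL_j) = T(α)L_{j+1} if α has positive codimension [Su2, Lemma 2.3]. Fix a subvariety Z ⊂ H_i of dimension e. For j ≥ 1 and a class α of codimension k ≤ i−j+e on H_j, put

$$\langle\alpha\rangle=\frac{T^{\,i-j}\big(\alpha\, L_j^{\,i-j+e-k}\big)\cdot Z}{L_i^{\,e}\cdot Z}.$$

Then ⟨α⟩ = ⟨Tα⟩ for k ≥ 1 and j < i. We use this identity as the definition when j = 0.

Define linear forms φ_j on polynomials in t by φ_j(t^k) = ⟨s_k(H_j)⟩. Then φ₀(t^k) = t_k for 1 ≤ k ≤ i. Put ∇g(t) = g(t)−g(t−1). Formula (1) becomes

$$\varphi_{j-1}(g)=\varphi_j(\nabla g)+\nabla g(0)+\nabla g(1)\qquad\text{if }g(0)=0.\tag{7}$$

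As in [Su2, §3], consider b_k(t) = t(t+1)⋯(t+k−1)/k!. Since ∇b_k = b_{k−1}, (7) gives φ₀(b_k) = φ_{k−1}(t)+k−1. Hence

$$d_k+k+1=\varphi_0(b_k)\qquad(k\le i).\tag{8}$$

In particular, whenever the terms are defined,

$$2(d_2+3)=t_1+t_2,\quad 2c_2=t_1-t_2,\quad 6c_3=t_1-t_3,\quad 24c_4=2t_1+t_2-2t_3-t_4.\tag{9}$$

Now let 2 ≤ i < m, and take Z to be a curve C of degree a. Since b_{i+1} = b_i·(t+i)/(i+1),

$$\frac{-K_{H_i}\cdot C}{a}=\frac{i\,d_i+\varepsilon}{i+1},\qquad \varepsilon=\varphi_0(t\,b_i).\tag{10}$$

Here ε is an average, with positive weights, of t₂,…,t_i and φ₀(t^{i+1}). The last term is at least 1/a and has weight 1/i!. So ε > 1/2, and ε ≥ 1 if a = 1.

**Lemma 6.1.** *Let 2 ≤ i < m and d_i ≥ 1. Then one of the following holds.*

*(a) H_i is a linear space or a quadric.*

*(b) −K_{H_i} = (d_i+1−c_{i+1})L_i, and the lines through a general point of H_i form a nondegenerate minimal family H_{i+1}. Moreover c_{i+1} ≥ 2, d_{i+1} ≥ 2, and*

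$$d_i=(i+1)(c_{i+1}-1)+\varepsilon,\qquad\varepsilon\ge1.\tag{11}$$

*(c) i = 2, d₂ = 4, and H₂ has pseudoindex 3.*

*Proof.* By (10), H_i is Fano. If d_i = 1, then (10) gives a ≤ 2, which is case (a).

Let d_i ≥ 2. A curve of degree a ≥ 2 satisfies −K·C > (4d_i+1)/3 ≥ d_i+1. So all rational curves of anticanonical degree at most d_i+1 are lines, and the pseudoindex satisfies ι ≥ (id_i+1)/(i+1).

If d_i = 2, then H_i is a plane or a quadric. If d_i ≥ 3 and (c) fails, then ι > d_i/2+1, so Pic H_i = ℤL_i by (F2). If ι ≥ d_i, the Kobayashi–Ochiai theorem gives (a). Otherwise d_i ≥ 5, and (F3) and (10) give (b). ∎

### 6.3. H₂ is of type (c)

A line of anticanonical degree 3 has ε = 1 in (10), so t₂ = 1. By (9), t₁ = 13. This suffices if m = 3. We show that m ≥ 4 is impossible.

A Fano fourfold of pseudoindex 3 has Picard number one or is ℙ²×ℙ² [BCDD]. In both cases −K_{H₂} = 3L₂. Applying (2) twice, with d₁ = 11, gives

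$$T^2(s_4(X))=12\,s_2(H_2)-11L_2^2 .$$

Let δ = L₂⁴. A general surface section of H₂ is a del Pezzo surface of degree δ, so Noether's formula gives s₂(H₂)·L₂² = 5δ−24. Positivity of s₄(X) then gives 49δ > 288, so δ ≥ 6.

The only del Pezzo fourfold of degree at least 6 is ℙ²×ℙ² [Fu]. There the displayed class is negative on a product of two lines, a contradiction.

### 6.4. H₂ is of type (b)

A nondegenerate variety of codimension at least two is not of type (a). So the chain continues up to H_m, and H_i is of type (b) for all 2 ≤ i < m.

If m = 3, then (9) gives t₁ > 6c₃ ≥ 12. If m = 4, then (9) gives 48 ≤ 24c₄ < 2t₁+t₂ < 3t₁, so t₁ > 16. Both cases are done.

Let m ≥ 5. By (11), d₄ = 5c₅−5+ε. So d₄ ≥ 4c₅−1 unless c₅ = 2 and ε = 1. In that case d₄ = 6 and t₂ = t₃ = t₄ = 1. Then (8) gives t₁ = 41, and (9) gives 6c₃ = 40, which is absurd.

Theorem C(1), applied to H₄, therefore gives c₄ ≤ c₅. Hence

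$$d_3=d_4+1+c_4\ge5c_4 .$$

Applied to H₃, it gives c₃ ≤ c₄. Hence

$$d_2=d_3+1+c_3>6c_3 .$$

So Theorem C(2) applies to H₂ in its linear span.

### 6.5. Conclusion

In the remaining cases, H₂ is a quadric or Theorem C(2) applies to it. In both cases there are integers y_j ≥ 1, not all equal to 1, such that

$$\mathrm{ch}(H_2)=(d_2+1)e^{L_2}-1-\sum_j\big(e^{y_jL_2}-e^{L_2}\big).$$

Take i = 2 and Z = H₂ in §6.2, and let 2 ≤ k ≤ d₂+2. Put g_k(y) = y^k−2(y−1)^k+(y−2)^k. Apply (7) twice, using φ₁(1) = d₁. This gives the integer

$$\varphi_0(t^k)=d_2+3-(-1)^kc_2-\sum_j\big(g_k(y_j)-g_k(1)\big).$$

The function g_k is convex on the positive integers, because the fourth central difference of t^k has non‑negative coefficients. Also g_k(2)−g_k(1) = 2^k−3−(−1)^k ≥ 0. So the sum is at least 2^k−3−(−1)^k. Since t₁ = d₂+3+c₂ and c₂ ≥ 1,

$$\varphi_0(t^k)\le t_1+2-2^k-\big(1+(-1)^k\big)(c_2-1)\le t_1+2-2^k .$$

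For k ≤ m the left side is a positive integer. Hence t₁ ≥ 2^k−1 for k = min(m, d₂+2).

It remains to exclude m > d₂+2. In that case put k = d₂+2 ≥ 3. By (9), 2^k−1 ≤ t₁ ≤ 2k+1. So k = 3, t₁ = 7, d₁ = 5 and m ≥ 4, and H₂ is a conic.

Apply Proposition 4.1 to the 2‑Fano manifold H₁. We obtain a morphism Q³ → H₁ under which L₁ pulls back to h and s₁(H₁) pulls back to 3h. On Q³ we also have s₂(H₁)·h = 2 and deg s₃(H₁) ≤ −6. Since h³ = 2, formula (2) gives

$$T(s_4(X))\cdot Q^3\le-24-12+24-10<0 .$$

This contradicts the positivity of ch₄(X), and Theorem A is proved. ∎

*Proof of Corollary A′.* We may assume that X ≇ ℙⁿ and m ≥ 2. If m = 2, then H₁ is a Fano manifold of positive dimension, and a rational curve in it sweeps out a rational surface through x.

Let m ≥ 3. Then H₂ contains a rational variety of dimension m−2. If H₂ is a quadric, this holds because d₂ ≥ m−2 by §6.5. In case (b), iterated cones over a point of H_m give a linear space of that dimension. In case (c) we have m = 3, and a line suffices.

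By a result of Miyaoka ([Ko, V.3.7.5]; see [AC, §2]), the evaluation map is generically injective over any complete subvariety of a minimal family whose curves are smooth at the base point. So we obtain a rational (m−1)‑fold in H₁, swept out by curves of H₂ through a general point.

This variety avoids the finitely many points of H₁ that correspond to curves singular at x. Otherwise, rational curves of anticanonical degree at most d₁ through a fixed point would cover H₁, which is impossible. A second application of Miyaoka's result gives a rational m‑fold through x. ∎
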